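# The strong Sylow theorem for integral group rings of groups with cyclic Sylow subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite group with a cyclic Sylow $p$-subgroup. We prove that for $p\le5$ every finite $p$-group of normalised units of $\mathbb ZG$ is conjugate in $\mathbb QG$ to a subgroup of $G$. For every $p\ge7$ this fails, already for simple groups $G$ with a Sylow $p$-subgroup of order $p^2$. Together with the theorem of Eisele and Margolis on Sylow subgroups of order $p$, this settles the question for every cyclic $p$-group.

## 1. Introduction

Let $G$ be a finite group, $p$ a prime and $V(\mathbb ZG)$ the group of units of augmentation $1$ in $\mathbb ZG$. One says that the *strong Sylow theorem* holds for $G$ at $p$ if every finite $p$-subgroup of $V(\mathbb ZG)$ is *rationally conjugate*, that is, conjugate by a unit of $\mathbb QG$, to a subgroup of $G$. In this article we determine the cyclic $p$-groups $D$ for which this theorem holds in all groups with Sylow $p$-subgroup $D$.

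The problem is the prime power case of the Zassenhaus conjectures. Weiss [We88, We91] proved these conjectures for nilpotent groups. Eisele and Margolis [EM18] disproved the weakest of them with a unit whose order is a product of two distinct primes. The prime power case is recorded as open, even for single units, in [MdR, §6] and [EM22, §1]. The latter paper also raises the prospect of a counterexample to the first Zassenhaus conjecture among the simple groups.

Our proofs have three ingredients. The first is the passage from $G$ to the normaliser and then to the centraliser of a subgroup of order $p$. This is the classical reduction of cyclic block theory, used for instance in [HL, §4] to locate trivial source modules, and we apply it to the bimodule defined by a unit. The second is the method of Luthar–Passi [LP] and Hertweck [He07], which compares eigenvalues in ordinary and modular representations. The third is the construction of global units from local ones, developed in [CW] and [EM18].

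For $g\in G$ and $u\in\mathbb ZG$, the *partial augmentation* $\varepsilon_g(u)$ is the sum of the coefficients of $u$ on the class of $g$. A unit with a negative partial augmentation is not rationally conjugate to a group element.

**Theorem** (Theorem 6.1). *Let $p\ge7$ and $a\ge2$. For infinitely many primes $q$, the simple group $G=\mathrm P\Omega^-_{p-1}(q)$ has a cyclic Sylow $p$-subgroup of order $p^a$, and $V(\mathbb ZG)$ contains a unit of order $p^2$ whose non-zero partial augmentations are $1,1,-1$.*

For $p=7$ these are groups $\mathrm{PSU}_4(q)$. Our second result shows that no smaller prime is possible. Unlike the first, it depends on the classification of finite simple groups.

**Theorem** (Theorem 6.2). *If $p\le5$ and $G$ has cyclic Sylow $p$-subgroups, then the strong Sylow theorem holds for $G$ at $p$.*

Several partial results were known for a cyclic Sylow subgroup $D$. Kimmerle (for $p=2$) and Hertweck [He08] showed that finite $p$-subgroups of $V(\mathbb ZG)$ are cyclic. Rational conjugacy was known for $p$-constrained groups, which covers $p=2$ (see [KM, Theorem 2.5]), and for $\mathrm{PSL}_2(q)$ with $p\nmid q$ [Ma]. The closest result is that of Eisele and Margolis [EM22], who proved it for all $G$ when $|D|=p$, and who also construct $p$-adic units in blocks of defect $1$ by gluing lattices.

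Sections 2 and 3 contain notation and quoted results. Section 4 restricts the partial augmentations of units when $D$ is cyclic. Section 5 prepares the counterexamples, and Section 6 proves the two theorems. Appendix A contains the computations for $p=3$ and $p=5$.

## 2. Preliminaries

### 2.1. General notation

We write $\mathbb Z_\ell$ for the $\ell$-adic integers, $v$ for the $p$-adic valuation, and $\mu_m\le\mathbb Z_p^\times$ for the group of $m$-th roots of unity when $m\mid p-1$. Ordinary characters count as Brauer characters in characteristic $0$. Throughout, $C=\langle c\rangle$ is a cyclic $p$-group.

Let $u\in V(\mathbb ZG)$ satisfy $u^{|C|}=1$, and let $\varphi$ be the Brauer character of a representation in characteristic $\ne p$. Letting $c$ act as $u$ gives a Brauer character of $C$, which we denote by $\varphi_u$.

### 2.2. Double action modules

Let $R$ be one of $\mathbb Q,\mathbb Z_\ell,\mathbb Q_\ell$, and let $u\in RG$ with $u^{|C|}=1$. Then $M(u)$ denotes $RG$ with the $C\times G$-action $(c^j,g)m=u^jmg^{-1}$. Its character is
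$$(c^j,g)\longmapsto\sum_{\chi\in\operatorname{Irr}(G)}\chi(u^j)\overline{\chi(g)}=|C_G(g)|\,\varepsilon_g(u^j).$$
Every $R[C\times G]$-module that restricts to the regular $RG$-module is of this form. Two such modules are isomorphic if and only if the units are conjugate in $RG$. See [MdR, §2].

**Lemma 2.1.** *Let $H$ be a finite group, $X$ a $\mathbb Z_p[C\times H]$-lattice that is projective over $H$, and $P$ a projective $\mathbb Z_pH$-lattice. If $\mathbb F_pC\otimes\operatorname{head}(P)$ is a quotient of $X$, then $\mathbb Z_pC\otimes P$ is a direct summand of $X$.*

*Proof.* Lift the surjection $\mathbb Z_pC\otimes P\to\mathbb F_pC\otimes\operatorname{head}(P)$ to a map into $X$. This map is injective on the heads of the underlying projective $\mathbb Z_pH$-lattices, so it is a split injection over $H$. A pure projective sublattice is a direct summand. ∎

## 3. Torsion units: quoted results

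Let $\sigma_j(u)$ be the sum of the coefficients of $u$ at the elements of order $p^j$.

**Theorem 3.1.** *Let $u\in V(\mathbb ZG)$ have order $p^k>1$.*

(a) *If $\varepsilon_g(u)\neq0$, then $g\ne1$ and the order of $g$ divides $p^k$* (Berman–Higman; [He07]).

(b) *$\sigma_j(u)\equiv\delta_{jk}\pmod p$. Moreover, $\varepsilon_h(u^p)$ is congruent modulo $p$ to the sum of the $\varepsilon_g(u)$ over the classes with $g^p$ conjugate to $h$* [CL].

(c) *The unit $u$ is rationally conjugate to an element of $G$ if and only if all its powers have non-negative partial augmentations* [MRSW].

(d) *For a Brauer character $\varphi$ in characteristic $\neq p$ we have $\varphi_u(c)=\sum_g\varepsilon_g(u)\varphi(g)$, summed over the classes of $p$-elements* [He07].

(e) *If $G$ has cyclic Sylow $p$-subgroups, then every finite $p$-subgroup of $V(\mathbb ZG)$ is cyclic* [He08].

(f) *If $D$ is a cyclic $p$-group, every torsion unit of augmentation $1$ in $\mathbb Z_pD$ lies in $D$* [We88].

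The next lemma is the local-global principle of [EM18, §6]. We recall the argument in the form that we need.

**Lemma 3.2.** *Let $G$ be non-abelian simple. Let $u_0\in\mathbb QG$ be a torsion unit with eigenvalue $1$ in every irreducible representation. Suppose that for each prime $\ell$ it is conjugate in $\mathbb Q_\ell G$ to an element of $\mathbb Z_\ell G$. Then $u_0$ is rationally conjugate to an element of $\mathbb ZG$.*

*Proof.* Choose $b_\ell$ with $b_\ell^{-1}u_0b_\ell\in\mathbb Z_\ell G$, and with $b_\ell=1$ for almost all $\ell$. The average $f$ of the powers of $u_0$ is an idempotent that is non-zero in every simple component. Hence the elements $z+(1-f)$ with $z\in(f\mathbb Q_\ell Gf)^\times$, which centralise $u_0$, have arbitrary reduced norm. So we may assume that every $b_\ell$ has reduced norm $1$.

As $G$ has no irreducible character of degree $2$, the Eichler condition holds. By strong approximation [CR, Theorem 51.13], the elements of $\mathbb QG$ of reduced norm $1$ are dense in the finite adeles of reduced norm $1$. The adeles conjugating $u_0$ into $\prod_\ell\mathbb Z_\ell G$ form a non-empty open subset, which therefore contains a rational point. ∎

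## 4. Units in groups with cyclic Sylow subgroups

In this section $G$ has a cyclic Sylow $p$-subgroup $D$ of order $p^a$, and $D_i\le D$ has order $p^i$. We view $E=N_G(D)/C_G(D)$ as a subgroup of $\mu_{p-1}$ and put $e=|E|$. Each class of non-trivial $p$-elements meets $D$ in one $E$-orbit, of length $e$.

### 4.1. Reduction to the centraliser $C_G(D_1)$

The decomposition in the next proof is a version of Carlson's decomposition of a module along the components of its variety [Ca]. For $k=1$ the proposition recovers the theorem of [EM22].

**Proposition 4.1.** *Let $u\in V(\mathbb ZG)$ have order $p^k>1$. There is $y\in D$ of order $p^k$ with $\varepsilon_y(u)=1$, and $u$ has partial augmentation $0$ at every other class of elements of order $p^k$.*

*Proof.* Let $|C|=p^k$, let $M=M(u)$ over $\mathbb Z_p$, and put $N=N_G(D_1)$. By Burnside's theorem $C_G(D_1)=K\rtimes D$ for a $p'$-group $K$, and $N/K\cong D\rtimes E$. The lattice $Y=M^K$ is a module for $C\times(D\rtimes E)$ and is free over $D$.

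*Step 1: decomposition of $Y$.* Choose generators $\kappa\in H^2(C,\mathbb Z_p)$ and $\tau\in H^2(D,\mathbb Z_p)$. Choose $\xi\in H^{2e}(G,\mathbb Z_p)$ restricting to the stable class $\tau^e$.

Let $L\le G$, and let $X$ be a $\mathbb Z_p[C\times L]$-lattice that is projective over $L$. Tensoring $X$ with
$$0\to\mathbb Z_p\to\mathbb Z_pC\to\mathbb Z_pC\to\mathbb Z_p\to0$$
shows that $\kappa$ induces a stable isomorphism $\Omega^2X\to X$. So $\Theta=\xi\kappa^{-e}$ acts on $H^j(C\times L,X)$ for $j\geq1$. For $L=D$ we also obtain a stable endomorphism $\vartheta_X=\tau\kappa^{-1}$ of $X$, and $\Theta=\vartheta^e$ on cohomology.

Decompose $Y$ into indecomposable $C\times D$-lattices. For $\alpha\in\mathbb F_p^\times$, let $Y_\alpha$ be the sum of the non-projective summands $X$ for which $\vartheta_X-\alpha$ is nilpotent. This does not depend on the lift of $\alpha$. On every other summand $\vartheta_X-\alpha$ is stably invertible.

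*Step 2: the structure of $Y_\alpha$.* Let $j\in\{1,2\}$. Eigenspaces below are generalised eigenspaces for eigenvalues modulo $p$.

If $g\notin N$, then $N\cap N^g$ is a $p'$-group, so $\xi$ restricts to zero on it. By the Mackey formula, restriction
$$H^j(C\times G,M)\longrightarrow H^j(C\times N,M)=H^j(C\times D,Y)^E$$
is therefore bijective on the part where $\Theta$ is invertible.

The group $E$ acts on $\tau$ by a faithful character. So it permutes regularly the eigenspaces of $\vartheta$ for the $e$-th roots of $\alpha^e$. Hence $H^j(C\times D,Y_\alpha)=H^j(C,Y_\alpha^D)$ is isomorphic to the $\alpha^e$-eigenspace of $\Theta$ on
$$H^j(C\times G,M)=H^j(C,M^G)=H^j(C,\mathbb Z_p).$$
The last equality holds because $u$ has augmentation $1$. This group is $0$ for $j=1$ and cyclic of order $p^k$ for $j=2$, where $\Theta$ acts as an integer $\beta$.

If $\alpha^e\not\equiv\beta \pmod p$, then $Y_\alpha^D$ is cohomologically trivial, hence free over $\mathbb Z_pC$. Otherwise a generator of $\hat H^0(C,Y_\alpha^D)$ gives a map $\mathbb Z_p\to Y_\alpha^D$ that is bijective on Tate cohomology. Then $Y^D_\alpha\cong\mathbb Z_p\oplus(\text{free})$.

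Now $Y_\alpha^D\cong(Y_\alpha)_D$ has no free summand, by Lemma 2.1. So $Y_\alpha=0$ in the first case. In the second case $Y_\alpha$ is free of rank one over $\mathbb Z_pD$, and by Theorem 3.1(f), $c$ acts as multiplication by some $d_\alpha\in D$.

*Step 3: characters.* Let $g\in D$ have order $p^k$. On the subgroup $\langle(c,g)\rangle$, the class $\tau$ restricts to $m\kappa$ for an integer $m$ prime to $p$. Put $\alpha=m\bmod p$.

If a summand $X$ does not belong to $Y_\alpha$, then $\vartheta_X-m$ is stably invertible and restricts to zero on this subgroup. So $X$ is projective over the subgroup, and its character vanishes at $(c,g)$. Thus the character of $Y$ at $(c,g)$ is $|D|$ if $\alpha^e\equiv\beta$ and $g=d_\alpha$, and it is $0$ otherwise.

On the other hand, the $p$-elements in $gK$ are the $K$-conjugates of $g$, and $C_G(g)=C_K(g)D$. By Theorem 3.1(a), the same character value is
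$$\frac1{|K|}\sum_{h\in K}|C_G(gh)|\,\varepsilon_{gh}(u)=|D|\,\varepsilon_g(u).$$
Therefore $\varepsilon_g(u)\in\{0,1\}$, and the value $1$ occurs for at most $e$ elements $g$, hence for at most one class. It does occur, by Theorem 3.1(b). ∎

### 4.2. Reduction to weights

Put $\bar G=G/O_{p'}(G)$ and fix a faithful linear character $\eta$ of $D$. Let $S\trianglelefteq\bar G$ contain $D$. A *weight system* is a finite multiset $\Pi$ of $p$-adic integers such that $\sum_{z\in\Pi}\eta^z$ is the restriction to $D$ of a Brauer character of $S$ in characteristic $\neq p$.

Let $n_i(\Pi)$ be the number of its elements of valuation $i$, and $n_\infty(\Pi)$ the multiplicity of $0$. We say that $\Pi$ has *level at most $i$* if all its non-zero elements have valuation at most $i$.

**Lemma 4.2.** *Suppose that for each $0\le i\le a-2$ there are weight systems $\Pi,\Pi'$ of level at most $i$ such that:*

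(A) *$\sum_{z\in\Pi,\,v(z)=i}\rho(z/p^i)\neq0$ for every character $\rho$ of finite order of $\mathbb Z_p^\times/E$;*

(B) *$p^{\max(i,1)-1}\,n_i(\Pi')>n_\infty(\Pi')$.*

*Then the strong Sylow theorem holds for $G$ at $p$.*

*Proof.* By Theorem 3.1(e) it suffices to treat a unit $u$ of order $p^k>1$, and we use induction on $k$. Let $y$ be as in Proposition 4.1. By induction and Theorem 3.1(b), $u^p$ is rationally conjugate to $y^p$.

Put $f(g)=\varepsilon_g(u)/e$ for $g\in D_{k-1}$. Then $f(1)=0$ and $\sum_gf(g)=0$. By Theorem 3.1(c) we must show that $f=0$. Suppose not, and put
$$F(z)=\sum_{g\in D_{k-1}}f(g)\eta(g)^z\qquad(z\in\mathbb Z_p).$$
This function is $E$-invariant, depends only on $z$ modulo $p^{k-1}$, and vanishes at $0$. Let $i\le k-2$ be the least valuation of an element $z$ with $F(z)\ne0$.

By Fourier inversion, $f$ is constant on the cosets of $D_i$. In particular it vanishes on $D_i$, and $p^i$ divides $\sigma:=\sigma_{i+1}(u)$. By Theorem 3.1(b), even $p^{\max(i,1)}$ divides $\sigma$. The average of $F$ over the elements of valuation $i$ is $-\sigma/(p-1)$.

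Let $\Pi$ be any weight system of level at most $i$. Induce the corresponding character to $\bar G$, and inflate it to a character $\varphi$ of $G$. By the Frattini argument, its weights consist of $|\bar G:S|$ translates of $\Pi$ by elements of $E$. Theorem 3.1(d) gives $\varphi_u=\varphi_y+|\bar G:S|\,d_\Pi$, where $|C|=p^k$ and
$$d_\Pi(c^j)=\sum_{z\in\Pi,\ v(z)=i}F(jz)\quad(p\nmid j),\qquad d_\Pi(c^j)=0\quad(p\mid j).$$
Averaging gives $\langle d_\Pi,1\rangle=-n_i(\Pi)\sigma/p$.

The constituents of $d_\Pi$ have order at most $p^{k-1-i}$, while the non-trivial constituents of $\varphi_y$ have order at least $p^{k-i}$. As $\varphi_u$ is a character, all non-trivial characters have non-negative multiplicity in $d_\Pi$, and $\langle d_\Pi,1\rangle\ge-n_\infty(\Pi)$.

If $\Pi$ satisfies (A), Fourier analysis on $\mathbb Z_p^\times/E$ shows that $d_\Pi\ne0$. Since $d_\Pi(1)=0$, this forces $\langle d_\Pi,1\rangle<0$. Hence $\sigma\ge p^{\max(i,1)}$. Now the inequality $n_\infty(\Pi')\ge n_i(\Pi')\sigma/p$ contradicts (B). ∎

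## 5. The groups $\mathrm P\Omega^-_{p-1}(q)$

### 5.1. Notation

Fix $p\ge7$ and $a\ge2$, and put $n=(p-1)/2$. By Dirichlet's theorem there are infinitely many primes $q$ such that
$$q\equiv3\pmod 4,\qquad q\text{ is a primitive root modulo }p,\qquad v(q^n+1)=a.$$
We take $q$ to be such a prime, *sufficiently large in terms of $p$ and $a$*. Let $\tilde G=\mathrm{Spin}^-_{2n}(q)$ and $G=\tilde G/Z(\tilde G)$. Then
$$|\tilde G|=q^{n(n-1)}(q^n+1)\prod_{j=1}^{n-1}(q^{2j}-1).$$
So a Sylow $p$-subgroup $D$ is cyclic of order $p^a$ and lies in a maximal torus $T$ of order $q^n+1$. We identify $D$ with its image in $G$.

The eigenvalues of $1\ne g\in D$ on the natural module are distinct, and they are permuted cyclically by the $q$-th power map. Hence $g$ is regular, $C_{\tilde G}(g)=T$, and $D$ is a trivial intersection subgroup. The centraliser in $W(D_n)$ of a negative $n$-cycle is generated by its square. Therefore $N_{\tilde G}(D)/T$ has order $n$ and acts on $D$ through the powers of $q^2$.

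Let $y\in D$ have order $p^2$, and put $x=y^p$ and $x'=x^q$. Let $\psi$ be the Legendre symbol modulo $p$. For $p\nmid j$, the element $x^j$ is conjugate to $x$ if $\psi(j)=1$, and to $x'$ otherwise. These two classes are distinct.

Let $|C|=p^2$, let $\zeta$ be a primitive $p$-th root of unity, and put $\mathfrak g=\sum_t\psi(t)\zeta^t$, so that $\mathfrak g^2=p^*:=\psi(-1)p$. For a Brauer character $\varphi$ in characteristic $\ne p$ there is an integer $\Delta(\varphi)$ with
$$\varphi(x^j)-\varphi(x'^j)=\psi(j)\Delta(\varphi)\mathfrak g\qquad\text{for all }j.$$
The multiplicity of the character $c\mapsto\zeta^t$ in $\varphi_x-\varphi_{x'}$ is $\psi(t)\Delta(\varphi)$. For $s=\pm1$ we consider the condition
$$\varphi_y+s(\varphi_x-\varphi_{x'})\ \text{ is a character of }C.\tag{$H_s$}$$
It holds if each primitive $p$-th root of unity is an eigenvalue of $y$ with multiplicity at least $|\Delta(\varphi)|$.

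### 5.2. Non-defining characteristic

**Lemma 5.1.** *Every non-trivial simple $\overline{\mathbb F}_p\tilde G$-module has a free summand on restriction to $D$. The restriction to $D$ of every non-trivial $\chi\in\operatorname{Irr}(\tilde G)$ contains the regular character.*

*Proof.* Since $D$ is a trivial intersection subgroup, the restriction of a simple module to $N_{\tilde G}(D)$ has at most one non-projective indecomposable summand [Al, §10]. That summand is a summand of a module induced from an indecomposable $T$-module, so its dimension is at most $np^a$. The dimensions of the non-trivial simple modules tend to infinity with $q$ [LS]. This proves the first claim.

As $\tilde G$ is perfect, the reduction of a lattice affording $\chi$ has a non-trivial composition factor. A free subquotient for $D$ is a summand, and it lifts to the lattice. ∎

If $\theta\in\operatorname{Irr}(T)$ is non-trivial on $D$, then it is in general position. Hence $\chi_\theta=\pm R_T^{\tilde G}(\theta)$ is irreducible of degree $|\tilde G|_{q'}/|T|$, with a sign independent of $\theta$ [DL].

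**Lemma 5.2.** *Let $\chi\in\operatorname{Irr}(\tilde G)$. Then $\Delta(\chi)=\pm1$ if $\chi=\chi_\theta$ with $\theta(x)\ne1$, and $\Delta(\chi)=0$ otherwise. Every irreducible Brauer character in characteristic $\ell\notin\{p,q\}$, including $\ell=0$, satisfies $(H_s)$ for both signs.*

*Proof.* For regular $g\in T$ we have $\chi(g)=\sum_\theta\langle\chi,R_T^{\tilde G}(\theta)\rangle\,\theta(g)$ by [DL, (7.6.2)]. Only the $\theta$ with $\theta(x)\ne1$ contribute to $\chi(x)-\chi(x')$. If $\chi=\chi_\theta$ for such a $\theta$, their total contribution is $\pm\mathfrak g$. This proves the first claim, and Lemma 5.1 then gives $(H_s)$ for $\ell=0$.

Let $\ell>0$ and $\Delta(\varphi)\neq0$. The block of $\varphi$ contains some $\chi_\theta$ with $\theta(x)\neq1$. Consider the $|T|_\ell$ distinct characters $\chi_{\theta\theta'}$, where $\theta'$ has $\ell$-power order. By the character formula [DL, Theorem 4.2], they agree on $\ell$-regular elements and their sum vanishes on $\ell$-singular elements.

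Each of them is therefore orthogonal, on the $\ell$-regular elements, to every irreducible character outside this set. So the set is a union of blocks [Na, Theorem 3.19]. Thus $\varphi$ is an integral multiple of the reduction of $\chi_\theta$. Being irreducible, it equals this reduction, and $(H_s)$ follows. ∎

### 5.3. Defining characteristic

The simple $\overline{\mathbb F}_qG$-modules are the modules $L(\lambda)$ with $\lambda$ restricted and trivial on $Z(\tilde G)$. In the usual coordinates such weights lie in $\mathbb Z^n$. For $p=7$ their coordinate sum is even, because $|Z(\tilde G)|=\gcd(4,q^3+1)=4$. Write $\chi_\lambda$ for the Weyl character.

The element $y$ is conjugate in the algebraic group to a torus element with coordinates $\omega^{z_1},\dots,\omega^{z_n}$. Here $\omega$ is a primitive $p^2$-th root of unity with $\omega^p=\zeta$, and the $z_j$ represent $\mu_{p-1}/\{\pm1\}$. On a weight $\mu$ it takes the value $\omega^{[\mu]}$, where
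$$[\mu]=\sum_j\mu_jz_j\pmod{p^2}.$$
Multiplication by $t\in\mu_{p-1}$ induces a signed permutation of the $z_j$. By Gauss's lemma, it lies in $W(D_n)$ if and only if $\psi(t)=1$.

**Lemma 5.3.** *For dominant $\lambda\in\mathbb Z^n$ we have $|\Delta(\chi_\lambda)|\le1$. There is a sign $s$ such that $\chi_\lambda$ satisfies $(H_s)$ for all dominant $\lambda$ trivial on $Z(\tilde G)$.*

*Proof.* Put $l_i=\lambda_i+n-i$ and $t_j=\zeta^{z_j}$. Weyl's formula [FH, (24.40)] gives
$$\chi_\lambda(x)-\chi_\lambda(x')=\frac{2\det(t_j^{l_i}-t_j^{-l_i})}{\det(t_j^{n-i}+t_j^{i-n})}.$$
This vanishes unless the $l_i$ are non-zero and distinct up to sign modulo $p$. In that case it equals, up to sign, its value for $l=(n,\dots,1)$. That value is $\prod_j(t_j-t_j^{-1})$, which has absolute value $\sqrt p$. Hence $|\Delta(\chi_\lambda)|\le1$, and $\Delta(\chi_\lambda)=0$ if $\lambda_n=0$.

Assume $\lambda_n\ne0$. Call a weight $\mu$ *useful* if it has a zero coordinate and $[\mu]$ is divisible by $p$ but not by $p^2$. Its $W(D_n)$-orbit is stable under all signed permutations. So if $\chi_\lambda$ has a useful weight, then every primitive $p$-th root of unity is an eigenvalue of $y$, and $(H_s)$ holds for both signs.

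*Let $p\ge11$,* so that $n\ge5$. Choose $r\in\{3,4\}$ with $r\equiv\sum_i\lambda_i\pmod2$. The numbers $\sum_{i<n}\lambda_i\pm\lambda_n-r$ are even and at least $-1$, hence non-negative. Since also $\lambda_i\ge1$ for $i<n$, we get $(1^r,0^{n-r})\le\lambda$. So all signed permutations of $(1^r,0^{n-r})$ are weights of $\chi_\lambda$.

It remains to find non-zero residues $b_1,\dots,b_r$ modulo $p$, distinct up to sign, with $v(\sum_jb_j^p)=1$. The polynomial
$$\phi(B)=\big(B^p+(1-B)^p-1\big)/p$$
has degree $p-1$ modulo $p$, and its derivative vanishes on $\mathbb F_p\setminus\{0,1\}$. So each of its fibres in this set has at most $n$ elements. Note that $n+5<p$.

- For $r=3$, choose $b\notin\{0,1,-1,2,\frac12\}$ with $\phi(b)\not\equiv0$, and take $b,1-b,-1$.
- For $r=4$, choose $b\notin\{0,1,\frac12,-2,3\}$ with $\phi(b)\not\equiv\phi(2)=\phi(-1)$, and take $b,1-b,-2,1$.

The sums are $p\phi(b)$ and $p(\phi(b)-\phi(2))$ respectively, as required.

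*Let $p=7$.* Modulo $49$ we have $\mu_6=\{\pm1,\pm18,\pm30\}$. If $\lambda_1\ge3$, then $(3,1,0)\le\lambda$, and $3+18=21$ provides a useful weight. For $\lambda=(2,2,\pm2)$ we have $l=(4,3,\pm2)$, so $\Delta=0$.

There remain the two weights $(2,1,\pm1)$, which have opposite values of $\Delta$. Since $2-18+30=14$, one of them, say $\lambda'$, gives $y$ all the eigenvalues $\zeta^t$ with $\psi(t)=1$. The other gives all those with $\psi(t)=-1$. Both satisfy $(H_s)$ if we choose $s$ with $s\Delta(\chi_{\lambda'})\le0$. ∎

**Proposition 5.4.** *With this sign $s$, every irreducible $q$-Brauer character of $G$ satisfies $(H_s)$.*

*Proof.* We first show that for restricted $\lambda$,
$$\operatorname{ch}L(\lambda)=\sum_\mu c_\mu\chi_\mu\quad\text{with}\quad\sum_\mu|c_\mu|\le K_1,$$
where $K_1$ depends only on $n$. Let $h<q$ be the Coxeter number and $\alpha_0$ the highest root. The dominant weights with $\langle\lambda+\rho,\alpha_0^\vee\rangle\le q(h-1)$ include the restricted ones, and they form a set closed downwards. Counting alcoves shows that this set meets each linkage class in a bounded number of weights.

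For $\lambda$ in this set, Jantzen's sum formula [Ja, II.8.19] bounds the character of the radical of the Weyl module by a sum of at most $h|\Phi^+|$ terms $\pm\chi_\mu$, with $\mu<\lambda$ linked to $\lambda$. By induction these Weyl modules have bounded length. By the linkage principle [Ja, II.6.13], the decomposition matrix of each class is then unitriangular, of bounded size and with bounded entries. The same holds for its inverse, which gives $K_1$.

All non-trivial powers of $y$ are regular. So Weyl's formula bounds the values of all $\chi_\mu$ at these powers by a constant $K_2$ depending only on $p$.

Let $\varphi$ be the Brauer character of $L(\lambda)$. Then $|\Delta(\varphi)|\le K_1$. If $\varphi(1)\ge p^2K_1(K_2+1)$, every $p^2$-th root of unity is an eigenvalue of $y$ with multiplicity at least $K_1$, so $(H_s)$ holds.

Otherwise, restriction to the simple root subgroups $\mathrm{SL}_2$ gives $\langle\lambda,\alpha^\vee\rangle<\varphi(1)$ for each simple root $\alpha$. So $\lambda$ lies in a finite set independent of $q$. As $q$ is large, $\lambda$ lies in the lowest alcove and $\operatorname{ch}L(\lambda)=\chi_\lambda$ [Ja, II.5.6]. Now Lemma 5.3 applies. ∎

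### 5.4. The prime $p$

Let $R=\mathbb Z_p[X]/(X^3-p^*X)$. Via $X\mapsto(0,\mathfrak g)$, this is the ring of pairs in $\mathbb Z_p\times\mathbb Z_p[\mathfrak g]$ that are congruent modulo $\mathfrak g$. Write $\operatorname{reg}$ for the regular character of $C$.

**Lemma 5.5.** *There is $A\in\mathrm{GL}_{p^2}(R)$ with $A^{p^2}=1$ and $\operatorname{tr}(A^j)=\operatorname{reg}(c^j)+\psi(j)X$ for all $j$.*

*Proof.* Put $f_\pm(B)=\prod_{\psi(t)=\pm1}(B-\zeta^t)\in\mathbb Z_p[\mathfrak g][B]$. Let $A_1$ be the direct sum of the companion matrices of $f_+$ and $(B^{p^2}-1)/f_-$. Then $A_1^{p^2}=1$ and $\operatorname{tr}(A_1^j)=\operatorname{reg}(c^j)+\psi(j)\mathfrak g$. Modulo $\mathfrak g$, the matrix $A_1$ has two unipotent Jordan blocks, of sizes $n$ and $p^2-n$.

Put $w=c-1$, and let $A_0$ be the matrix of $c$ on the ideal $I=(p,w^n)$ of $\mathbb Z_pC$. This lattice has character $\operatorname{reg}$. We have $w^np\in pI$, and
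$$w^{p^2}=-\sum_{0<j<p^2}\binom{p^2}{j}w^j\in(p^2,pw^p)\subseteq pI.$$
So the two generators of $I/pI$ generate submodules of dimension at most $n$ and $p^2-n$. Since $\dim I/pI=p^2$, the reduction of $A_0$ has the same Jordan type as that of $A_1$. (This is an instance of Kawata's splitting of reductions of Heller lattices [Ka].)

After a change of basis the two reductions are equal. Take $A=(A_0,A_1)$. ∎

**Lemma 5.6.** *There is a projective $\mathbb Z_pG$-lattice $\Gamma$ such that $\mathbb Z_pC\otimes\Gamma$ is a direct summand of $M(y)$, and such that each $\chi\in\operatorname{Irr}(G)$ with $\Delta(\chi)\ne0$ occurs exactly once in $\Gamma$.*

*Proof.* Let $U$ be a Sylow $q$-subgroup of $G$ and $\gamma$ a regular linear character of $U$. The Gelfand–Graev character $\operatorname{Ind}_U^G\gamma$ is multiplicity-free and contains each $\chi_\theta$ that is trivial on $Z(\tilde G)$ [DM, Chapter 14]. It is afforded by a projective lattice over an unramified extension of $\mathbb Z_p$.

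The Frobenius automorphism of this extension sends $\gamma$ to $\gamma^p$. So does conjugation by the following element or its inverse, where $p$ is read in $\mathbb F_q$:
$$\operatorname{diag}(p^{n-1},\dots,p,1,1,p^{-1},\dots,p^{1-n})\in \mathrm{SO}^-_{2n}(q).$$
This element induces an inner automorphism of $G$. Indeed, if $p\equiv1\pmod4$, then $\mathrm{SO}^-_{2n}(q)=\Omega^-_{2n}(q)\times\{\pm1\}$. If $p\equiv3\pmod 4$, then $p$ is a square modulo $q$ by quadratic reciprocity, so the element is a square and lies in $\Omega^-_{2n}(q)$.

The projective character is therefore Galois invariant. As there are no Schur indices over finite fields, it is afforded by a projective $\mathbb Z_pG$-lattice $\Gamma$. The head of $\Gamma$ is multiplicity-free, and it has no trivial constituent because $\gamma\ne1$.

Let $V$ be a non-trivial simple $\mathbb F_pG$-module with endomorphism field $k$. Then $M(y)$ maps onto $V\otimes_kV^*$, with $C$ acting through $y$ on the first factor and $G$ on the second. By Lemma 5.1 the first factor has a summand $kC$, so $M(y)$ maps onto $\mathbb F_pC\otimes V^*$. Taking all $V$ together, we see that $\mathbb F_pC\otimes\operatorname{head}(\Gamma)$ is a quotient of $M(y)$. Apply Lemma 2.1. ∎

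**Proposition 5.7.** *For either sign $s$, there is a $\mathbb Z_p[C\times G]$-lattice that restricts to the regular $\mathbb Z_pG$-lattice and has the character of $[M(y)]+s\big([M(x)]-[M(x')]\big)$.*

*Proof.* Consider the central element
$$\delta=q^{-n(n-1)}\Big(\sum_{g\in x^G}g^{-1}-\sum_{g\in x'^G}g^{-1}\Big)\in\mathbb Z_pG.$$
If $\Delta(\chi)\neq0$, then $|x^G|/\chi(1)=q^{n(n-1)}$ by Lemma 5.2. So for every $\chi\in\operatorname{Irr}(G)$, the element $\delta$ acts on a module with character $\bar\chi$ as the scalar $\Delta(\chi)\mathfrak g$. Hence $\delta^3=p^*\delta$, and $R$ acts on $\Gamma$ via $X\mapsto s\delta$.

Let $c$ act on $\Gamma_A=R^{p^2}\otimes_R\Gamma$ through the matrix $A$ of Lemma 5.5. Both $\Gamma_A$ and $\mathbb Z_pC\otimes\Gamma$ restrict to $p^2$ copies of $\Gamma$ over $G$. By Lemma 5.6, the difference of their characters at $(c^j,g)$ is
$$\sum_\chi s\,\psi(j)\Delta(\chi)\mathfrak g\,\overline{\chi(g)}=s\sum_\chi\big(\chi(x^j)-\chi(x'^j)\big)\overline{\chi(g)}.$$
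Replacing the summand $\mathbb Z_pC\otimes\Gamma$ of $M(y)$ by $\Gamma_A$ gives the required lattice. ∎

## 6. The strong Sylow theorem

**Theorem 6.1.** *Let $p\ge7$ and $a\ge2$, and let $G=\mathrm P\Omega^-_{p-1}(q)$ and $y,x,x'$ be as in §5.1. There are a sign $s$ and a unit $u\in V(\mathbb ZG)$ of order $p^2$ whose non-zero partial augmentations are*
$$\varepsilon_y(u)=1,\qquad\varepsilon_x(u)=s,\qquad\varepsilon_{x'}(u)=-s.$$
*In particular, $u$ is not rationally conjugate to an element of $G$.*

*Proof.* Take $s$ from Lemma 5.3 and put $\Psi=[M(y)]+s([M(x)]-[M(x')])$. The restriction of $\Psi$ to $G$ is the class of the regular module.

Over $\mathbb Q$, the virtual module $\Psi$ has non-negative multiplicities by Lemma 5.2. It is therefore the class of a module, which is $M(u_0)$ for some $u_0\in\mathbb QG$.

For a prime $\ell\ne p$, the class $\Psi$ is a virtual projective $\mathbb Z_\ell[C\times G]$-module. After extension of scalars, the multiplicities of the projective indecomposable modules in $\Psi$ are the multiplicities of the linear characters of $C$ in $\varphi_y+s(\varphi_x-\varphi_{x'})$, where $\varphi$ runs through the irreducible $\ell$-Brauer characters. They are non-negative by Lemma 5.2 and Proposition 5.4. So $\Psi$ is the class of a projective lattice, whose restriction to $G$ is regular. For $\ell=p$, Proposition 5.7 provides a lattice with the character of $\Psi$ and regular restriction.

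By §2.2, $u_0$ is conjugate in $\mathbb Q_\ell G$ to an element of $\mathbb Z_\ell G$ for every $\ell$. In each irreducible representation, the eigenvalue $1$ has the same multiplicity for $u_0$ as for $y$. This multiplicity is positive by Lemma 5.1. Lemma 3.2 now yields a rational conjugate $u\in\mathbb ZG$ of $u_0$.

The character of $\Psi$ gives the stated partial augmentations. It also shows that $u^p$ is rationally conjugate to $x$, so $u$ has order $p^2$. ∎

**Theorem 6.2.** *If $p\le5$ and $G$ has a cyclic Sylow $p$-subgroup $D$, then the strong Sylow theorem holds for $G$ at $p$.*

*Proof.* We verify the hypothesis of Lemma 4.2, which is empty unless $|D|\ge p^2$. If $D\trianglelefteq\bar G$, take $S=D$ and $\Pi=\Pi'=\{p^i\}$. This covers $p=2$.

Otherwise a minimal normal subgroup $S$ of $\bar G$ is non-abelian simple, of order divisible by $p$. It contains $D$, because a group with cyclic Sylow $p$-subgroups and a quotient of order $p$ is $p$-nilpotent.

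By the classification, $S$ is of Lie type over a field $\mathbb F_q$ with $p\nmid q$. If $d$ is the order of $q$ modulo $p$, then the $d$-th cyclotomic polynomial occurs exactly once in the order polynomial of $S$ [GLS, §4.10]. For $p\in\{3,5\}$ this leaves two families. In each, let $N$ be the natural module of the corresponding matrix group, and choose $\eta$ suitably.

* **(I)** $S$ is $\mathrm{PSL}_2(q)$, or $\mathrm{PSL}_3(q)$ with $p\mid q+1$, or $\mathrm{PSU}_3(q)$ with $p\mid q-1$. Here $-1\in E$, and the weights of $N$ are $\pm1$ and $\nu\le1$ zeros.
* **(II)** $p=5$ divides $q^2+1$, and $S$ is one of $\mathrm{PSL}_m(q)$ or $\mathrm{PSU}_m(q)$ with $4\le m\le7$, $\mathrm{PSp}_4(q)$, $\mathrm{PSp}_6(q)$, $\Omega_7(q)$, $\mathrm P\Omega_8^-(q)$, ${}^2B_2(q)$. Here $E=\mu_4$, and the weights of $N$ are the elements of $\mu_4$ and $\nu\le4$ zeros. The value $\nu=4$ occurs only for $\mathrm P\Omega^-_8(q)$.

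Propositions A.1 and A.2 provide the required weight systems. ∎

Combining the two theorems with [EM22] gives the answer to our question.

**Corollary 6.3.** *The strong Sylow theorem holds at $p$ for all finite groups with a cyclic Sylow $p$-subgroup of order $p^a$ if and only if $a\le1$ or $p\le5$.*

## Appendix A. Weight systems for $p=3$ and $p=5$

We keep the notation of the proof of Theorem 6.2 and write $S^bN$ for the $b$-th symmetric power. The module $S^bN\otimes(S^bN)^*$ is always a module for $S$. So is $S^bN$ if $\dim N$ divides $b$, or if $\nu=4$ and $b$ is even. Symmetric powers were used in this way for $\mathrm{PSL}_2(q)$ in [Ma].

**Proposition A.1.** *In case* (I), *for each $i\ge0$ there is a weight system of level at most $i$ satisfying* (A) *and* (B).

*Proof.* For $\nu=0$, take $S^{2p^i}N$. Its weights of valuation at least $i$ are $0$ and $\pm2p^i$, each with multiplicity $1$.

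For $\nu=1$ and $i=0$, take $N\otimes N^*$. The weights $0,\pm1,\pm2$ have multiplicities $3,2,1$.

For $\nu=1$ and $i\ge1$, take $S^bN$ with $b=2\cdot3^i$ if $p=3$, and $b=3\cdot5^i$ if $p=5$. A weight $z$ with $|z|\le b$ has multiplicity $\lfloor(b-|z|)/2\rfloor+1$. The multiplicity of $p^i$ exceeds the sum of those of $2p^i$ and $3p^i$, which gives (A). For $p=3$ we have $n_i=3^i+3>3^i+1=n_\infty$. For $p=5$ we have $n_i>2(5^i+1)>(3\cdot5^i+1)/2=n_\infty$. This gives (B). ∎

**Proposition A.2.** *In case* (II), *for each $i\ge0$ there are weight systems of level at most $i$ satisfying* (A) *and* (B) *respectively.*

*Proof.* The weights lie in $\mathbb Z[\mathbf i]\subset\mathbb Z_5$, where $\mathbf i^2=-1$. We may assume that $\pi=2+\mathbf i$ has valuation $1$. Put $\|z\|=|\operatorname{Re}z|+|\operatorname{Im}z|$ and $Q=5^{i/2}$. The least value of $\|z\|$ on the non-zero multiples of $\pi^i$ is $L_i=\|\pi^i\|$. It is odd and lies between $Q$ and $\sqrt2\,Q$, and
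$$L_1,\dots,L_5=3,\ 7,\ 13,\ 31,\ 79.$$

Counting monomials shows that $z$ has multiplicity $g(b-\|z\|)$ in $S^bN$, where $g(j)=0$ for $j<0$ and
$$\sum_{j\ge0} g(j)t^j=(1-t)^{-\nu}(1-t^2)^{-2}.$$

| $\nu$ | $g(0),\dots,g(6)$ |
|---|---|
| 0 | 1, 0, 2, 0, 3, 0, 4 |
| 1 | 1, 1, 3, 3, 6, 6, 10 |
| 2 | 1, 2, 5, 8, 14, 20, 30 |
| 3 | 1, 3, 8, 16, 30, 50, 80 |
| 4 | 1, 4, 12, 28, 58, 108, 188 |

*Condition* (A). Take $S^bN\otimes(S^bN)^*$ with $2b=\|(1+\mathbf i)\pi^i\|\le2Q$. This module has the weight $(1+\mathbf i)\pi^i$. Its non-zero weights divisible by $\pi^i$ lie in the three $\mu_4$-orbits of $\pi^i$, $(1+\mathbf i)\pi^i$ and $2\pi^i$.

The values of $\rho$ are roots of unity of $5$-power order. A vanishing sum of such roots with positive integer coefficients involves at least five distinct roots. So (A) holds.

*Condition* (B) *for $i\le2$.* Let $W=S^bN$ with $b=1,3,6$ for $i=0,1,2$. Since $2b<L_{i+1}$, the module $W\otimes W^*$ has level at most $i$. We have
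$$n_\infty=g(b)^2+\sum_{j=1}^b4j\,g(b-j)^2.$$
Applying the Cauchy–Schwarz inequality to the residue classes modulo $\pi^i$ gives $n_\infty+n_i\ge(\dim W)^2/5^i$. The pairs $(\dim W,n_\infty)$ are as follows.

| | $\nu=0$ | $\nu=1$ | $\nu=2$ | $\nu=3$ | $\nu=4$ |
|---|---|---|---|---|---|
| $i=0$ | (4, 4) | (5, 5) | (6, 8) | (7, 13) | (8, 20) |
| $i=1$ | (20, 28) | (35, 65) | (56, 208) | (84, 596) | |
| $i=2$ | (84, 176) | (210, 828) | (462, 5340) | (924, 27900) | |

In the first two rows $(\dim W)^2/5^i>2n_\infty$, and in the third $(\dim W)^2/25>\frac65n_\infty$. This gives (B) in all these cases.

For $\nu=4$ and $i=1$, take the quotient of $S^6N^*$ by the multiples of the invariant quadratic form. Here $n_\infty=188-58=130$. The weights $\pi$, $(1+\mathbf i)\pi$, $5$, $2\pi$ have multiplicities $24,11,4,1$, so $n_1=160>n_\infty$.

For $\nu=4$ and $i=2$, take $S^{12}N$. Then $n_\infty=g(12)=2100$, whereas $5n_2\ge20\,g(5)=2160$.

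*Condition* (B) *for $i\ge3$ and $\nu=0$.* Take $S^bN$, where $b\le 2Q+2$ is the least multiple of $4$ with $b\ge\|(1+\mathbf i)\pi^i\|$. All its weights are divisible by $1+\mathbf i$, and $b<\sqrt{10}\,Q$, so its level is at most $i$. We have $n_i\ge4$ and $n_\infty=b/2+1\le Q+2<4\cdot5^{i-1}$.

*Condition* (B) *for $i\ge3$ and $\nu\ge1$.* Take $S^bN$, where $b$ is the largest even integer below $L_{i+1}$ that is divisible by $\dim N$ if $\nu\le3$. Then $b\ge L_{i+1}-14$. Put $l=L_i+1$. The function $g$ is non-decreasing, and
$$g(2j)=\sum_{r=0}^{2}\binom{\nu}{2r}\binom{j-r+\nu+1}{\nu+1}\qquad(j\ge2).$$
Comparing these sums term by term, and using $\nu+1\le5$, we obtain
$$\frac{n_i}{n_\infty}\ge\frac{4\,g(b-l)}{g(b)}\ge4\varrho^5,\qquad\text{where }\varrho=1-\frac{l}{b-2}.$$
For $i=3$ we have $b\ge28$ and $l=14$. For $i=4$ we have $b\ge70$ and $l=32$. In both cases $\varrho>\frac25$. For $i\ge5$,
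$$\varrho\ge1-\frac{\sqrt2\,Q+1}{\sqrt5\,Q-16}>\frac14.$$
In each case $4\cdot5^{i-1}\varrho^5>1$, which gives (B). ∎
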